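# The sharp Sobolev exponent for the spherical maximal operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spherical maximal operator $\mathcal S$ on $\mathbb R^n$ is bounded on $L^p$ only for $p>n/(n-1)$. A conjecture going back to Hajłasz and Onninen (2004) asserts that $f\mapsto\nabla\mathcal Sf$ is nevertheless bounded from $W^{1,p}$ to $L^p$ for $1<p\le n/(n-1)$. We decide this conjecture for every $n\ge2$ and every $p$. The bound holds if and only if $p>(2n-1)/(2n-2)$.

## 1. Introduction

Let $n\ge 2$, let $\sigma$ be the normalized surface measure on $S^{n-1}$, and put
$$A_rf(x)=\int_{S^{n-1}} f(x+r\omega)\,d\sigma(\omega),\qquad \mathcal Sf(x)=\sup_{r>0}A_r|f|(x).$$
Sobolev functions are restricted to spheres in the sense of traces.

### Known results

Stein [14] (for $n\ge3$) and Bourgain [1] (for $n=2$) proved that $\mathcal S$ is bounded on $L^p$ exactly when $p>n/(n-1)$. Following Kinnunen's work on ball averages [8], Hajłasz and Onninen [7] observed that in this range
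$$\|\nabla \mathcal Sf\|_p\le C\|\nabla f\|_p. \tag{1}$$

They raised the problem of smaller exponents. The conjecture, as recorded in [6], is that $\mathcal S$ is bounded from $W^{1,p}$ to the homogeneous space $\dot W^{1,p}$ for all $1<p\le n/(n-1)$. Hajłasz and Liu gave supporting evidence in [4, 5]. To my knowledge, the bound had been neither proved nor disproved for any $p$ in this range.

The other well-known question of [7] concerns centered ball averages at $p=1$. It was recently answered by OpenAI [13] in the plane and by Long [9] in all dimensions. Those theorems concern bounded kernels, whereas $\sigma$ is singular.

### The result

Set
$$p_*=\frac{2n-1}{2n-2},$$
the midpoint of $1$ and $n/(n-1)$.

**Theorem.** *Let $n\ge2$ and $1<p<\infty$.*

**(a)** *If $p>p_*$, then for every $f\in W^{1,p}(\mathbb R^n)$ we have $\mathcal Sf\in W^{1,p}_{\rm loc}(\mathbb R^n)$ and $\|\nabla\mathcal Sf\|_p\le C_{n,p}\|\nabla f\|_p$.*

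**(b)** *If $p\le p_*$, then $\|\nabla \mathcal Sf\|_p/\|f\|_{W^{1,p}}$ is unbounded over nonzero $f\in C_c^\infty(\mathbb R^n)$. Moreover, there is a compactly supported $0\le f\in W^{1,p}(\mathbb R^n)$ with $\mathcal Sf\notin W^{1,p}_{\rm loc}(\mathbb R^n)$.*

Part (a) is new for $p_*<p\le n/(n-1)$, and all of part (b) is new. For example, the circular maximal operator satisfies (1) exactly for $p>3/2$, although it is bounded on $L^p$ only for $p>2$. By [5, Proposition 1.2], part (b) also shows that the theorem of Hajłasz and Liu on maximal potentials does not extend to all $1<p<n$.

### Method

We start from the idea behind González-Riquelme's gradient bound for polar fractional maximal functions [3, Lemmas 4, 5 and 8], which builds on [2, 10, 11]. One formula for the gradient of a maximal function comes from translating an optimal ball. A second comes from varying the ball while keeping a boundary point fixed. Combining the two cancels the worst term.

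In [3] the fixed point is the point at which the maximal function is evaluated. Here the radial derivative vanishes at an optimal radius, so we may fix *any* point of the optimal sphere. Section 2 shows that we may even fix a different point at each scale.

The spheres through a fixed point form a light cone in $(x,r)$-space. Derivatives along this cone are controlled by the energy flux of the wave equation (Section 3). In Section 4 we choose the fixed point where $|\nabla f|$ is large and average over this choice, which produces the exponent $p_*$. Anchor points in thin shells, with exceptional sets of quadratic size, also appear in Long's work [9] on solid averages. The counterexample in Section 6 is independent of the rest of the paper.

### Notation and tools

Implicit constants depend only on $n$, $p$ and fixed auxiliary functions. We write $M$ for the Hardy–Littlewood maximal operator, $\langle F\rangle_I$ for the mean of $F$ over $I$, and
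$$q=\frac n{n-1}=2p_*-1,\qquad \nu=\frac{n-1}2 .$$
Let $P_{\le l}$ and $P_l=P_{\le l}-P_{\le l-1}$ be the usual smooth Littlewood–Paley operators, with $P_l$ localizing to $2^{l-1}\le|\xi|\le2^{l+1}$.

Besides textbook harmonic analysis [15], we use one result, and only for $n=2$. It is the local smoothing estimate of Mockenhaupt, Seeger and Sogge [12]: there is $\gamma\in(0,1/4]$ such that
$$\|e^{\pm is\sqrt{-\Delta}}h\|_{L^4(\mathbb R^2\times[1/2,3])}\lesssim 2^{l(1/4-\gamma)}\|h\|_4 \tag{2}$$
whenever $l\ge1$ and $\hat h$ is supported in $2^{l-1}\le|\xi|\le 2^{l+1}$.

## 2. A pointwise bound for the gradient

For $g\in L^1_{\rm loc}(\mathbb R^n;\mathbb R^n)$ and $v\in S^{n-1}$ define
$$T_vg(x,s)=\int_{S^{n-1}}(\omega-v)\,\big(\omega\cdot g(x+s\omega)\big)\,d\sigma(\omega).$$
For each $x$ this is a locally integrable vector-valued function of $s>0$. The weight $\omega-v$ vanishes at the point $x+sv$ of the sphere.

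For an interval $I$ put
$$\operatorname{osc}(F,I)=\frac1{|I|^2}\int_I\int_I|F(s)-F(t)|\,ds\,dt .$$
This is a seminorm in $F$, and $\langle|F-\langle F\rangle_I|\rangle_I\le\operatorname{osc}(F,I)\le2\langle|F|\rangle_I$.

Throughout, $\delta=2^{-j}$ with $j\ge4$, and $I(r,\delta)=[r-\delta r,\,r+\delta r]$. Define
$$\mathfrak m_\delta g(x,r)=\min_{v\in S^{n-1}}\operatorname{osc}\big(T_vg(x,\cdot),I(r,\delta)\big).$$
Define $\mathfrak n_\delta g(x,r)$ in the same way with a maximum over $v$. Both are continuous in $(x,r)$, by continuity of translations in $L^1_{\rm loc}$. We write $\mathfrak m_\delta^*g(x)$ and $\mathfrak n_\delta^*g(x)$ for their suprema over $r>0$. These two maximal operators commute with translations and dilations.

The operator $\mathfrak n_\delta$ is sublinear. For $\mathfrak m_\delta$ we use instead
$$\mathfrak m_\delta(g+h)\le\mathfrak m_\delta g+\mathfrak n_\delta h. \tag{3}$$
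Polar coordinates give a constant $C_1=C_1(n)$ such that
$$\mathfrak m_\delta g(x,r)\le\mathfrak n_\delta g(x,r)\le\frac{C_1}{\delta r^n}\int_{\{y:\,|y-x|\in I(r,\delta)\}}|g(y)|\,dy. \tag{4}$$

**Lemma 1.** *Let $0\le f\in C_c^\infty(\mathbb R^n)$ and $g=\nabla f$. Then $\mathcal Sf$ is Lipschitz, and almost everywhere*
$$|\nabla\mathcal Sf|\lesssim Mg+\sum_{j\ge4}\mathfrak m^*_{2^{-j}}g .$$

*Proof.* The functions $A_rf$ are uniformly Lipschitz, so $\mathcal Sf$ is Lipschitz. Let $x$ be a point of differentiability. The function $U(s)=A_sf(x)$ attains its maximum over $[0,\infty)$ at some $r$. Since $\mathcal Sf-A_rf$ is nonnegative and vanishes at $x$,
$$\nabla\mathcal Sf(x)=A_rg(x).$$
If $r=0$, this is bounded by $Mg(x)$. Assume that $r>0$, and put
$$V(s)=\int\omega\,\big(\omega\cdot g(x+s\omega)\big)\,d\sigma(\omega),\qquad\text{so that}\qquad T_vg(x,s)=V(s)-vU'(s).$$

The divergence theorem gives
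$$\int_0^st^{n-1}A_tg(x)\,dt=s^{n-1}\int\omega f(x+s\omega)\,d\sigma(\omega).$$
Differentiating in $s$, we obtain
$$A_sg(x)=V(s)+\tfrac{n-1}n\langle g\rangle_{B(x,s)}.$$
It therefore suffices to bound $V(r)$.

Let $I_j=I(r,2^{-j})$ and $m_j=\mathfrak m_{2^{-j}}g(x,r)$. Let $v_j$ attain the minimum defining $m_j$, and put
$$\mu_j=\langle V-v_jU'\rangle_{I_j}.$$
Then $|\mu_4|\lesssim Mg(x)$. Also $\mu_j\to V(r)$, because $U'(r)=0$ and $|v_j|=1$.

Subtracting $V-v_{j+1}U'-\mu_{j+1}$ from $V-v_jU'-\mu_j$ gives
$$\big\langle\,|(v_{j+1}-v_j)U'+\mu_{j+1}-\mu_j|\,\big\rangle_{I_{j+1}}\le2m_j+m_{j+1}. \tag{5}$$
Since $U$ is maximal at $r$, the mean of $U'$ is nonnegative on the left half of $I_{j+1}$ and nonpositive on the right half. Some convex combination of these two means is zero. Hence there is a probability density $w\le2/|I_{j+1}|$ on $I_{j+1}$ with $\int wU'=0$.

Integrating the vector in (5) against $w$ yields
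$$|\mu_{j+1}-\mu_j|\le4m_j+2m_{j+1}.$$
Thus $|V(r)|\le|\mu_4|+6\sum_{j\ge4}m_j$. ∎

## 3. Spheres through a fixed point

For $y\in\mathbb R^n$ let $\Omega_y=\{x:1/2\le|x-y|\le3\}$. For $x\in\Omega_y$ define
$$\mathcal C_{y,\delta}h(x)=\operatorname{osc}\Big(T_{v}h(x,\cdot),\ \big[|x-y|-4\delta,\ |x-y|+4\delta\big]\Big),\qquad v=\frac{y-x}{|y-x|}.$$

**Lemma 2.** *For all $y\in\mathbb R^n$ and $h\in L^q(\mathbb R^n;\mathbb R^n)$,*
$$\int_{\Omega_y}(\mathcal C_{y,\delta}h)^q\,dx\lesssim\delta\,\|h\|_q^q .$$

*Proof.* We may take $y=0$. Write $\Omega=\Omega_0$ and $v=-x/|x|$. The operator is sublinear and is pointwise bounded by $C_\delta\|h\|_q$, so by density we may assume that $h$ is Schwartz.

For $|t|\le1/4$ and $x\in\Omega$ put
$$E_th(x)=T_vh(x,|x|+t).$$
Let $h_0=P_{\le0}h$ and $h_l=P_lh$ for $l\ge1$. We claim that, for $k\in\{0,1\}$ and $l\ge0$,
$$\|\partial_t^kE_th_l\|_{L^1(\Omega)}\lesssim2^{kl}\|h\|_1, \tag{6}$$
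$$\|\partial_t^kE_th_l\|_{L^2(\Omega)}\lesssim2^{(k-\nu)l}\|h\|_2. \tag{7}$$

*Proof of (6).* It suffices to show that, for continuous $H\ge0$,
$$\int_\Omega\int_{S^{n-1}}|\omega-v|\,H\big(x+(|x|+t)\omega\big)\,d\sigma(\omega)\,dx\lesssim\|H\|_1. \tag{8}$$
Indeed, we can then take $H=|h_l|$ and $H=|Dh_l|$.

Put $\psi_z(x)=|z-x|-|x|$. If $\omega=(z-x)/|z-x|$, then $\nabla\psi_z(x)=v-\omega$. Average the left side of (8) over the parameter interval $[t,t+\eta]$, and use polar coordinates about $x$. All radii are at least $1/4$, so the average is at most a constant times
$$\int H(z)\,\frac1\eta\int_{\Omega\cap\{t\le\psi_z\le t+\eta\}}|\nabla\psi_z|\,dx\,dz
=\int H(z)\,\frac1\eta\int_t^{t+\eta}\mathcal H^{n-1}\big(\Omega\cap\{\psi_z=\tau\}\big)\,d\tau\,dz .$$
Here we used the coarea formula.

For $|\tau|>|z|$ the level set is empty. For $|\tau|<|z|$ it is a hyperplane or one sheet of a two-sheeted hyperboloid with foci $0$ and $z$. It therefore bounds a convex set, and its area inside $B(0,3)$ is at most that of $\partial B(0,3)$. Letting $\eta\to0$ proves (8).

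*Proof of (7).* For $l=0$, use $\|h_0\|_\infty+\|Dh_0\|_\infty\lesssim\|h\|_2$. Now let $l\ge1$.

Write $\int e^{i\xi\cdot\omega}d\sigma(\omega)=b(|\xi|)$, and set $\theta=\xi/|\xi|$ and $\rho=s|\xi|$. Differentiating this identity once and twice in $\xi$ shows that, for a constant vector $v$, the Fourier transform of $T_vh_l(\cdot,s)$ is
$$\big(-b''(\rho)\theta+ib'(\rho)v\big)(\theta\cdot\hat h_l)-\frac{b'(\rho)}\rho\big(\hat h_l-\theta(\theta\cdot\hat h_l)\big).$$

By the asymptotics of Bessel functions [15, Chapter VIII],
$$b(\rho)=\rho^{-\nu}\sum_\pm c_\pm e^{\pm i\rho}+O(\rho^{-\nu-1})\qquad(\rho\ge1/4),$$
and each derivative of the error is also $O(\rho^{-\nu-1})$. The leading part of the Fourier transform is thus
$$\rho^{-\nu}\sum_\pm c_\pm e^{\pm i\rho}(\theta\mp v)(\theta\cdot\hat h_l).$$

Define a solution $\Phi$ of the wave equation $\partial_s^2\Phi=\Delta\Phi$ by
$$\hat\Phi(\xi,s)=\sum_\pm c_\pm e^{\pm is|\xi|}\,\frac{\theta\cdot\hat h_l(\xi)}{i|\xi|^{\nu+1}} .$$
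For $1/4\le s\le4$ we obtain
$$T_vh_l=s^{-\nu}(\nabla_x\Phi-v\,\partial_s\Phi)+Z_1+vZ_2, \tag{9}$$
where $Z_1$ and $Z_2$ do not depend on $v$. Identity (9) holds pointwise for every $v$, so we may substitute $v=-x/|x|$.

By Plancherel's theorem, each $Z\in\{Z_1,Z_2\}$ satisfies
$$\|\partial_s^kZ(\cdot,s)\|_2\lesssim2^{(k-\nu-1)l}\|h\|_2\qquad(k=0,1,2).$$
Since $\sup_s|F|\lesssim\int(|F|+|F'|)\,ds$ on $[1/4,4]$, it follows that
$$\big\|\sup_s|\partial_s^kZ|\big\|_2\lesssim2^{(k-\nu)l}\|h\|_2\qquad(k=0,1).$$
This handles the remainders.

For the main term let $e=|\nabla_x\Phi|^2+|\partial_s\Phi|^2$. The wave equation gives $\partial_se=2\operatorname{div}\operatorname{Re}(\overline{\partial_s\Phi}\,\nabla_x\Phi)$. Hence
$$\frac d{d\tau}\int_{|x|<\tau}e(x,\tau+t)\,dx=\int_{|x|=\tau}\Big|\nabla_x\Phi+\frac x{|x|}\partial_s\Phi\Big|^2(x,\tau+t)\,d\mathcal H^{n-1}(x).$$
Integrating over $\tau>0$ and using Plancherel's theorem, we get
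$$\int_{\mathbb R^n}|\nabla_x\Phi-v\,\partial_s\Phi|^2(x,|x|+t)\,dx\le\sup_s\int e(x,s)\,dx\lesssim2^{-2\nu l}\|h\|_2^2 .$$
The same argument applies to the solution $\partial_s\Phi$, with an extra factor $2^{2l}$. This proves (7).

*Conclusion.* Interpolate (6) and (7), giving weight $2/n$ to (7). Since $2\nu/n=1/q$,
$$\|\partial_t^kE_th_l\|_{L^q(\Omega)}\lesssim2^{(k-1/q)l}\|h\|_q .$$
As $0<1/q<1$, for $|t|,|t'|\le4\delta$ we deduce
$$\|E_th-E_{t'}h\|_{L^q(\Omega)}\lesssim\sum_{l\ge0}2^{-l/q}\min(1,2^l\delta)\,\|h\|_q\lesssim\delta^{1/q}\|h\|_q .$$
Average over $t,t'$ and apply Minkowski's inequality. ∎

## 4. Estimates at the critical exponent

**Lemma 3.** *For $g\in L^{p_*}(\mathbb R^n;\mathbb R^n)$ and $\lambda>0$, the set*
$$F=\Big\{x:\sup_{1\le r\le2}\mathfrak m_\delta g(x,r)>2\lambda\Big\}$$
*satisfies $|F|\lesssim\lambda^{-p_*}\|g\|_{p_*}^{p_*}$, uniformly in $\delta$.*

*Proof.* Take a finite Borel representative of $g$. For $\tau\ge0$ put $g_\tau=g\mathbf 1_{\{|g|\le\tau\}}$, which belongs to $L^q$.

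Fix $x\in F$ and $r\in[1,2]$ with $\mathfrak m_\delta g(x,r)>2\lambda$. On the shell $\mathcal A=\{y:|y-x|\in I(r,\delta)\}$ consider the finite measure
$$d\mu=C_1\delta^{-1}|g|\mathbf 1_{\mathcal A}\,dy.$$
By (4), its mass exceeds $2\lambda$. Let $\tau_0$ be the least $\tau\ge0$ with $\mu\{|g|>\tau\}\le\lambda$. It exists by right continuity. Then $\tau_0>0$, and
$$\mu\{|g|\ge\tau_0\}\ge\lambda. \tag{10}$$

Let $y\in\mathcal A$ satisfy $|g(y)|\ge\tau_0$. By (4), we have $\mathfrak n_\delta(g-g_{|g(y)|})(x,r)\le\lambda$. Then (3) gives
$$\mathfrak m_\delta g_{|g(y)|}(x,r)>\lambda.$$
We test the minimum defining $\mathfrak m_\delta$ with $v=(y-x)/|y-x|$. We have $x\in\Omega_y$. The interval $[|x-y|-4\delta,|x-y|+4\delta]$ contains $I(r,\delta)$ and is at most four times as long. Therefore
$$\lambda<16\,\mathcal C_{y,\delta}g_{|g(y)|}(x).$$

Raise this to the power $q$ and integrate with respect to $\mu$ over the set in (10). This gives
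$$\lambda^{q+1}\lesssim\frac1\delta\int|g(y)|\,\mathbf 1_{\Omega_y}(x)\,\big(\mathcal C_{y,\delta}g_{|g(y)|}(x)\big)^q\,dy .$$
The right side does not involve $r$, and its integrand is jointly measurable in $(x,y)$.

Integrate over $x\in F$, and apply Lemma 2 for each fixed $y$:
$$\lambda^{q+1}|F|\lesssim\iint_{\{|g(z)|\le|g(y)|\}}|g(y)|\,|g(z)|^q\,dz\,dy .$$
Since $q=2p_*-1$, the integrand is at most $|g(y)|^{p_*}|g(z)|^{p_*}$ on the region of integration. Thus
$$|F|\lesssim\big(\lambda^{-p_*}\|g\|_{p_*}^{p_*}\big)^2. \tag{11}$$

Finally, tile $\mathbb R^n$ by unit cubes $Q$. The set $F\cap Q$ depends only on $g\mathbf 1_{7Q}$. So (11) gives
$$|F\cap Q|\le|F\cap Q|^{1/2}\lesssim\lambda^{-p_*}\int_{7Q}|g|^{p_*}.$$
Summing over $Q$ completes the proof. ∎

**Lemma 4.** *For $\delta=2^{-j}$, $g\in L^{p_*}$ and $\lambda>0$,*
$$|\{\mathfrak m^*_\delta g>\lambda\}|\lesssim j\,\lambda^{-p_*}\|g\|_{p_*}^{p_*}.$$

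*Proof.* Take the Calderón–Zygmund cubes $Q$ of $|g|^{p_*}$ at height $\lambda^{p_*}$. They are disjoint dyadic cubes with
$$\langle|g|\rangle_Q\le2^n\lambda,\qquad\sum_Q|Q|\le\lambda^{-p_*}\|g\|_{p_*}^{p_*},$$
and $|g|\le\lambda$ almost everywhere outside them.

For $k\in\mathbb Z$, let $g^{(k)}$ be the restriction of $g$ to those cubes whose side length satisfies $\delta2^k<\ell(Q)<2^k$. Each cube is used at most $j$ times, so
$$\sum_k\|g^{(k)}\|_{p_*}^{p_*}\le j\|g\|_{p_*}^{p_*}.$$

Let $x\notin\bigcup7Q$ and $2^k\le r\le2^{k+1}$. The shell in (4) meets no cube with $\ell(Q)\ge2^k$. The cubes with $\ell(Q)\le\delta2^k$ that meet it lie in its $\sqrt n\,\delta2^k$-neighborhood, which has measure $O(\delta r^n)$. So (4) gives
$$\mathfrak n_\delta(g-g^{(k)})(x,r)\le C_2\lambda$$
with $C_2=C_2(n)$. By (3),
$$\{\mathfrak m_\delta^*g>(C_2+2)\lambda\}\subset\bigcup_Q7Q\ \cup\ \bigcup_k\Big\{x:\sup_{2^k\le r\le2^{k+1}}\mathfrak m_\delta g^{(k)}(x,r)>2\lambda\Big\}.$$
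Apply the rescaled Lemma 3 to each $g^{(k)}$, sum over $k$, and replace $\lambda$ by $\lambda/(C_2+2)$. ∎

## 5. Proof of part (a)

To sum over $j$ we need some decay in $\delta$ at one larger exponent. This follows from standard estimates for spherical means.

**Lemma 5.** *There is $\gamma\in(0,1/4]$ such that $\|\mathfrak n_\delta^*g\|_4\lesssim\delta^\gamma\|g\|_4$.*

*Proof.* For a polynomial $\phi$ put
$$A^\phi_sh(x)=\int\phi(\omega)h(x+s\omega)\,d\sigma(\omega).$$
Its multiplier is $\sum_\pm e^{\pm is|\xi|}a_\pm(s\xi)$, where $a_\pm$ are symbols of order $-\nu$ away from the origin [15, Chapter VIII].

Let $l\ge1$, and let $h$ be a Schwartz function with $\hat h$ supported in $2^{l-1}\le|\xi|\le2^{l+1}$. We claim that
$$\|A_s^\phi h\|_{L^4(\mathbb R^n\times[1/2,3])}\lesssim2^{-l(1/4+\gamma)}\|h\|_4. \tag{12}$$
For $n\ge3$, interpolate the fixed-time $L^2$ bound $2^{-l\nu}$ with the trivial $L^\infty$ bound. This gives (12) with $\gamma=1/4$. For $n=2$, the multiplier $a_\pm(s\xi)$, smoothly cut off to $|\xi|\sim2^l$, has a kernel of $L^1$ norm $O(2^{-l/2})$. So (12) follows from (2).

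Since $\partial_sA_s^\phi h=\sum_iA_s^{\omega_i\phi}\partial_ih$, each $s$-derivative in (12) costs a factor $2^l$. The inequality $\sup|F|^4\lesssim\int(|F|^4+|F|^3|F'|)\,ds$ and Hölder's inequality now give
$$\Big\|\sup_{1/2\le s\le3}|\partial_s^kA_s^\phi h|\Big\|_4\lesssim2^{l(k-\gamma)}\|h\|_4\qquad(k=0,1).$$
The components of $T_v$ are combinations of finitely many operators $A_s^\phi$, with coefficients bounded uniformly in $v$. Hence, for Schwartz $g$,
$$\Big\|\sup_{1\le r\le2}\mathfrak n_\delta(P_lg)(\cdot,r)\Big\|_4\lesssim2^{-l\gamma}\min(1,2^l\delta)\,\|P_lg\|_4 .$$
For the low frequencies and $1\le r\le2$,
$$\mathfrak n_\delta(P_{\le0}g)(x,r)\lesssim\delta\sup_{B(x,3)}|DP_{\le0}g|\lesssim\delta Mg(x).$$

For $2^m\le r\le2^{m+1}$, write $g=P_{\le-m}g+\sum_{l\ge1}P_{l-m}g$ and rescale these bounds. For each $l$, bound the supremum over $m\in\mathbb Z$ by the $\ell^4$ norm. Using $\sum_m\|P_mg\|_4^4\lesssim\|g\|_4^4$, we obtain
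$$\|\mathfrak n_\delta^*g\|_4\lesssim\Big(\delta+\sum_{l\ge1}2^{-l\gamma}\min(1,2^l\delta)\Big)\|g\|_4\lesssim\delta^\gamma\|g\|_4 .$$
The case of general $g\in L^4$ follows by density, (4) and Fatou's lemma. ∎

*Proof of Theorem (a).* The range $p>n/(n-1)$ is known [7], so let $p_*<p\le n/(n-1)$. In particular $p<4$ and $p\le n$.

Given $g\in L^p$ and $K,\lambda>0$, split $g$ at height $K\lambda$. By (3) and Lemmas 4 and 5,
$$|\{\mathfrak m_\delta^*g>2\lambda\}|\lesssim j\lambda^{-p_*}\int_{|g|>K\lambda}|g|^{p_*}+\delta^{4\gamma}\lambda^{-4}\int_{|g|\le K\lambda}|g|^4 .$$
Multiply by $\lambda^{p-1}$ and integrate in $\lambda$. With $K=\delta^{-\gamma}$ this gives
$$\|\mathfrak m_\delta^*g\|_p^p\lesssim\big(jK^{p_*-p}+\delta^{4\gamma}K^{4-p}\big)\|g\|_p^p\lesssim j\,2^{-j\gamma(p-p_*)}\|g\|_p^p .$$
The $p$-th roots are summable in $j$. Lemma 1 therefore proves (1) for $0\le f\in C_c^\infty$.

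Now let $f\in W^{1,p}$. Replacing $f$ by $|f|$, we may assume $f\ge0$. For $h\in W^{1,p}$, the divergence theorem gives
$$A_rh(x)=\frac1{|B(x,r)|}\int_{B(x,r)}\Big(h(y)+\frac1n(y-x)\cdot\nabla h(y)\Big)dy .$$
Hence
$$\sup_r|A_rh|\le Mh+M_1(\nabla h),\qquad\text{where } M_1g(x)=\sup_r r\langle|g|\rangle_{B(x,r)}.$$
The fractional maximal operator $M_1$ is bounded from $L^p$ to $L^{np/(n-p)}$ when $1<p<n$, and from $L^n$ to $L^\infty$.

Choose $0\le f_m\in C_c^\infty$ converging to $f$ in $W^{1,p}$. Taking $h=f-f_m$ shows that $\mathcal Sf_m\to\mathcal Sf$ in $L^p_{\rm loc}$. The gradients $\nabla\mathcal Sf_m$ are bounded in $L^p$. Weak compactness gives $\mathcal Sf\in W^{1,p}_{\rm loc}$, together with (1). ∎

## 6. Proof of part (b)

We place small bumps at integer points of a line. The maximal function is nearly twice as large when one sphere passes through two bumps as when no sphere does. At scale $R$, about $R^{1/2}$ bumps suffice to make these two situations alternate about $R$ times. To reach the endpoint $p=p_*$, we reuse most of the bumps at many scales.

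Throughout this section $1<p\le p_*$, so that $n-(n-1)p\ge1/2$.

### Step 1: a set of integers

Let $N$ be a large integer. For $k\ge0$ put
$$R_k=N4^k,\qquad G_k=\Big\{\sum_{0\le i<k}\epsilon_i4^i:\epsilon_i\in\{0,1\}\Big\},$$
$$X_k=\{0,\dots,N-1\}+NG_k,\qquad D_k=2NG_k .$$
Then $\#D_k=2^k$ and $D_k\subset[0,2R_k/3)$. Expansion in base $4$ (the Moser–de Bruijn decomposition) gives
$$X_k+D_k=\{0,1,\dots,R_k-1\}. \tag{13}$$

Define
$$Y_0=X_1,\qquad Y_{k+1}=Y_k\cup(D_k+2R_k)\cup(Y_k+4R_k).$$
Since $X_{k+2}=X_{k+1}\cup(X_{k+1}+4R_k)$, induction shows that
$$X_k\subset X_{k+1}\subset Y_k\subset[0,2R_k),\qquad\#Y_k=2^k(2N+k/2).$$
In particular, the three pieces of $Y_{k+1}$ have disjoint convex hulls.

Call a bounded component of the complement of a set a *gap*. The interval $[3R_k,7R_k/2]$ lies in the gap between the second and third pieces of $Y_{k+1}$, at distance at least $R_k/3$ from both. By (13), each number $3R_k+i/2$, with $i=0,\dots,R_k-1$, is the midpoint of a point of $D_k+2R_k$ and a point of $X_k+4R_k$. Each later step of the recursion produces two copies of every existing gap.

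Thus $Y=Y_N\subset\mathbb Z$ has $\frac52N2^N$ elements. For each $0\le k<N$ there are $2^{N-1-k}$ intervals $J=[a_J,a_J+R_k/2]$, with $a_J\in\mathbb Z$, such that:

1. $\operatorname{dist}(J,Y)\ge R_k/3$.
2. Each $a=a_J+i/2$, with $i=0,\dots,R_k-1$, is the midpoint of two distinct points of $Y$, both within distance $2R_k$ of $a$.

All these intervals, over all $k$, lie in different gaps of $Y$. They are therefore disjoint.

### Step 2: oscillation of the maximal function

Fix $K=K(n)\ge1$ with $(1+2/K)^{n-1}\le4/3$, and fix $0<\varepsilon<1/(4+24K)$. Let $0\le\varphi\in C_c^\infty(B(0,\varepsilon))$ be radial and nonzero. Put
$$f_N(x)=\sum_{s\in Y}\varphi(x-se_1).$$
The bumps have disjoint supports, so
$$\|f_N\|_{W^{1,p}}^p\simeq\|\nabla f_N\|_p^p\simeq N2^N. \tag{14}$$

Write $\mathcal S\varphi(x)=H(|x|)$. When $|x|=d$ is large, only radii $d+t$ with $|t|\le\varepsilon$ contribute. As $d\to\infty$, the surface integral of $\varphi$ over such a sphere converges to $\int_{\mathbb R^{n-1}}\varphi(t,z)\,dz$, uniformly in $t$. Consequently
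$$d^{n-1}H(d)\to c>0. \tag{15}$$

Take an interval $J$ of level $k$, write $R=R_k$, and let $a$ be as in property 2. Let $z\in\mathbb R^{n-1}$ satisfy $KR\le|z|\le2KR$. Since $R\ge N$, the terms $o(1)$ below tend to zero as $N\to\infty$, uniformly in all these choices.

The point $(a,z)$ has the same distance $d$ from two bump centers, and $|z|\le d\le(1+2/K)|z|$. By radial symmetry, one radius is optimal for both bumps. So (15) gives
$$\mathcal Sf_N(a,z)\ge2H(d)\ge\big(\tfrac32-o(1)\big)c|z|^{1-n}.$$

Now put $a'=a+1/4\in J$. Since $a'\in\frac14+\frac12\mathbb Z$, the numbers $|s-a'|$, $s\in Y$, differ pairwise by at least $1/2$. By property 1 they are all at least $R/3$. On $[R/3,\infty)$, the function $t\mapsto(t^2+|z|^2)^{1/2}$ has derivative at least $1/(1+6K)$.

The distances from $(a',z)$ to the bump centers therefore differ pairwise by more than $2\varepsilon$. Every sphere centered at $(a',z)$ meets at most one bump, and so
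$$\mathcal Sf_N(a',z)\le\sup_{d\ge|z|}H(d)\le(1+o(1))\,c|z|^{1-n}.$$

For all large $N$ we conclude that
$$\mathcal Sf_N(a,z)-\mathcal Sf_N(a+\tfrac14,z)\ge\tfrac c4|z|^{1-n}. \tag{16}$$

By Hölder's inequality, the integral of $|\partial_1\mathcal Sf_N|^p$ over the segment $[a,a+\frac14]\times\{z\}$ is $\gtrsim R^{-(n-1)p}$. Sum over the $R$ values of $a$ and integrate in $z$. This gives
$$\int_{J\times\mathbb R^{n-1}}|\partial_1\mathcal Sf_N|^p\gtrsim R^{\,n-(n-1)p}\ge R^{1/2}=N^{1/2}2^k .$$
Summing over the disjoint intervals $J$ and using (14), we obtain
$$\|\nabla\mathcal Sf_N\|_p^p\gtrsim\sum_{k=0}^{N-1}2^{N-1-k}N^{1/2}2^k\simeq N^{1/2}\,\|f_N\|_{W^{1,p}}^p. \tag{17}$$
This proves the first assertion of (b).

### Step 3: a single function

For $m\ge1$ choose large $N_m$ with $2^{-mp}N_m^{1/2}\to\infty$. For parameters $t_m>0$ put
$$u_m(x)=\frac{2^{-m}}{\|\nabla f_{N_m}\|_p}\,t_m^{1-n/p}f_{N_m}(x/t_m).$$
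Then $\|\nabla u_m\|_p=2^{-m}$.

Let $\Gamma_m$ be the union of the segments used in Step 2 for $f_{N_m}$, dilated by $t_m$. It is a compact set that does not contain $0$. Let $\eta_m>0$ be the minimum of the right side of (16), rescaled to $u_m$.

As $t_m\to0$, three things happen.

- The sets $\Gamma_m$ and $\operatorname{supp}u_m$ shrink to the origin.
- $\eta_m\to\infty$, because $p<n$.
- $\mathcal Su_m=O(t_m^{n-n/p})\to0$ uniformly outside any neighborhood of the origin, because $p>1$.

Each $\mathcal Su_l$ is bounded. We can therefore choose the $t_m$ inductively so that $\Gamma_m\cup\operatorname{supp}u_m\subset B(0,2^{-m})$ and
$$\mathcal Su_l\le2^{-l-1}\eta_m\quad\text{on }\Gamma_m\qquad\text{whenever }l\ne m .$$

The function $f=\sum_mu_m$ is nonnegative and compactly supported. By the Poincaré inequality, the series converges in $W^{1,p}$. On $\Gamma_m$ we have
$$\mathcal Su_m\le\mathcal Sf\le\mathcal Su_m+\eta_m/2 .$$

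Suppose that $\mathcal Sf\in W^{1,p}(B(0,1))$. Take a representative that is absolutely continuous on almost every line parallel to $e_1$. By continuity along those lines, it satisfies the last display on the whole of almost every segment of $\Gamma_m$. It therefore satisfies the rescaled form of (16) there, with half the constant.

The computation leading to (17) now gives
$$\int_{B(0,1)}|\partial_1\mathcal Sf|^p\gtrsim2^{-mp}N_m^{1/2}$$
for every $m$. The right side tends to infinity, which is a contradiction. ∎
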